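\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\He}{He}

\begin{document}
\title{A central limit theorem for Hilbert's sixteenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lerario and Lundberg proved that a random hypersurface of degree $d$ in $\RP^n$ from the real Fubini-Study ensemble has on average $\Theta(d^n)$ components. We determine the fluctuations of the number $b_0$ of components. For every $n\geq 2$ there is $v>0$ such that
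$$\Var b_0\sim v\,d^n\qquad\text{and}\qquad \frac{b_0-\EE b_0}{\sqrt{v\,d^n}}\longrightarrow \mathcal N(0,1).$$
The same holds for every window $[\alpha d,d]$, $\alpha<1$, of eigenspaces of the Laplacian on $S^n$, and for a single eigenspace when $n$ is large. For a single eigenspace in any dimension we prove new bounds on the variance; on $S^2$ it lies between $d^{1-o(1)}$ and $d^{5/2+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}

Hilbert's sixteenth problem is concerned with the components of a smooth real hypersurface of degree $d$ in $\RP^n$. If the defining polynomial is drawn at random, the number of components becomes a random variable, and one asks for its mean, its variance and its limit law.

For $n=1$ one counts zeros of a trigonometric polynomial. In the classical Gaussian model the mean and the variance have order $d$ and the limit law is normal \cite{GW}. The proofs use that the number of zeros is the integral of a local expression. For $n\geq2$ no such formula is available: to decide whether two pieces of the zero set belong to the same component, one may have to follow them across the whole space.

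Let $H_{n,l}$ be the space of spherical harmonics of degree $l$ on $S^n$. For $\alpha\in[0,1]$ consider the window
$$H=H_{[\alpha d,d]}=\bigoplus_{\lfloor\alpha d\rfloor\leq l\leq d,\ d-l\text{ even}}H_{n,l}.$$
A \emph{random polynomial} $f$ is a standard Gaussian vector in $H$ for the $L^2(S^n)$ scalar product, which we rescale so that $\EE f(x)^2=1$. The case $\alpha=0$ is the real Fubini-Study ensemble, and $\alpha=1$ gives random spherical harmonics. We write $b_0$ for either $b_0(Z_{\RP^n}(f))$ or $b_0(Z_{S^n}(f))$.

The main theorem of Lerario and Lundberg \cite{LL} states that $\EE b_0=\Theta(d^n)$. Nazarov and Sodin \cite{NS1,NS2} proved that $b_0/d^n$ converges to a constant, and Sarnak and Wigman \cite{SW} obtained the corresponding law for topological types.

Fluctuations have been understood for stationary fields on $\RR^n$ with \emph{integrable} covariance. For these, Beliaev, McAuley and Muirhead found the asymptotics of the variance \cite{BMM3}, and McAuley \cite{Mc} proved a central limit theorem, extending \cite{BMM2}; positivity of the limiting variance needs further hypotheses. No window falls in this class, because its rescaled covariance oscillates and decays like $r^{-(n+1)/2}$ for $\alpha<1$ and like $r^{-(n-1)/2}$ for $\alpha=1$. For the Euclidean limits of the windows, in a box of side $d$, the general bound of \cite{BMM3} gives variance $O(d^{(3n-1)/2})$ and $O(d^{(3n+1)/2})$ respectively. In the other direction, Nazarov and Sodin \cite{NS3} showed that for $n=2$ the variance is at least a small positive power of $d$. To our knowledge the order of the variance was not known for any window with $n\geq2$.

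\begin{thm}\label{main}
Let $n\geq2$ and $\alpha\in[0,1)$, or let $n\geq10^6$ and $\alpha=1$. There is a constant $v>0$ such that, as $d\to\infty$,
$$\Var b_0=(v+o(1))\,d^n\qquad\text{and}\qquad\frac{b_0-\EE b_0}{\sqrt{v\,d^n}}\longrightarrow\mathcal N(0,1)\quad\text{in law}.$$
\end{thm}

For example, the number of ovals of a real Fubini-Study curve of degree $d$ has Gaussian fluctuations of order $d$. For spherical harmonics in the remaining dimensions we prove the following.

\begin{thm}\label{harm}
Let $\alpha=1$, $n\geq2$ and $\gamma>0$. For all large $d$,
$$d^{\,n-1-\gamma}\leq\Var b_0\leq d^{\,n+1-10^{-5}}.$$
If $n=2$, then moreover $\Var b_0=O(d^{5/2}\sqrt{\log d})$.
\end{thm}

\begin{remark}
On $S^2$ the bounds recorded in \cite{NS3} are $d^\sigma$, with $\sigma>0$ unspecified, and $d^{4-2/15}$. For the planar limit, \cite{BMM3} gives the exponent $7/2$. At a range of nonzero levels the variance of the planar count is at least of order $d^3$ \cite{BMM1}, so the exponent $5/2$ reflects a cancellation at the level zero.
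\end{remark}

\subsection{The method, and what remains open}
The difficulty is that a few large components might carry much of the variance. We rule this out without any information on percolation of the zero set. The key step is Lemma \ref{regular}: the mean number of components is a $C^{1,1/18}$ function of a perturbation, uniformly in $d$. Its proof combines two earlier ideas. One is the reduction of the topology to the values of $f$ at its almost singular points, due to Nazarov and Sodin \cite{NS3}. The other is the change of measure of Aizenman, Kesten and Newman \cite{AKN} for percolation clusters. We then pass to the Wiener chaos expansion, which McAuley and Muirhead \cite{MM} used for the clusters of the discrete free field.

We do not determine the order of the variance, or the limit law, for $\alpha=1$ and $2\leq n<10^6$. The threshold has not been optimized, but our argument needs fast decay of the covariance. In particular the prediction $\Var b_0=d^{2+o(1)}$ of Bogomolny and Schmit \cite{BS} on $S^2$ remains open.

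\subsection{Plan of the paper}
Section 2 treats a toy model, which will be applied twice. Theorem \ref{main} is deduced from four lemmas in Section 3, and Theorem \ref{harm} is proved in Section 4. The lemmas are proved in Section 5. The Appendix contains the facts we need on the covariance.

\section{A toy model: perturbations with small supports}

Let $M$ be $\RP^n$ with all lengths multiplied by $d$. By a \emph{function} on $M$ we mean a function on the sphere of radius $d$ with the parity of $d$; when it is evaluated near a point of $M$, a lift is understood. The \emph{domains} of $G$ are the components of $\{G\neq0\}\subset M$. For the projective count every domain has weight $1$. For the spherical count its weight is half the number of components of its preimage. Let $N(G)$ be the total weight.

Almost surely the zero set of $f$ is regular. Its components on $S^n$ are then the edges of a tree whose vertices are the nodal domains. The antipodal map reverses no edge if $d$ is even, and exactly one if $d$ is odd. Hence $b_0(Z_{S^n}(f))=2N(f)-1$, while $b_0(Z_{\RP^n}(f))$ is $N(f)-1$ for even $d$ and $N(f)$ for odd $d$. So it suffices to study $N$.

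Let $\xi=(\xi_i)$ be a finite jointly Gaussian family, possibly vector valued. Consider $G=F+\sum_i\varphi_i(\xi_i)$, where $F$ is a fixed continuous function and $\varphi_i(\xi_i)$ is a continuous function, supported in a fixed closed set $A_i$ and depending measurably on $\xi_i$. Let $n_S(\xi)$ be the total weight of the domains $\cC$ of $G$ with $\{i:\overline{\cC}\cap A_i\neq\emptyset\}=S$. A domain remains a domain when $G$ is changed away from its closure. Therefore \emph{$n_S$ depends only on $\xi_S=(\xi_i)_{i\in S}$}.

For a fixed vector $\theta$ and $j\geq1$ put
\begin{equation}\label{count}
\phi_j(u)=\sum_{j\leq|S|<2j}\EE n_S(\xi+u\theta)\leq\frac1j\,\EE\sum_S|S|\,n_S(\xi+u\theta).
\end{equation}
The following is a Gaussian version of the argument of \cite{AKN}.

\begin{lemma}\label{toy}
Suppose that $\phi_j$ is finite and that, whenever $|S|<2j$, the Cameron-Martin norm of $\theta_S$ for the law of $\xi_S$ is at most $a\sqrt{|S|}$. Put $b=1/(a\sqrt j)$. Then for $k=1,2$ and an absolute constant $C$,
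$$|\phi_j^{(k)}(u)|\leq Cb^{-k}\big(\phi_j(u+b)+\phi_j(u-b)\big).$$
\end{lemma}

\begin{proof}
By the Cameron-Martin formula,
$$\EE n_S(\xi+(u+w)\theta)=\EE\big[n_S(\xi+u\theta)\,e^{wY_S-w^2\EE Y_S^2/2}\big],$$
where $Y_S$ is a centered Gaussian variable with $b^2\EE Y_S^2\leq2$. Differentiation at $w=0$ produces the factors $Y_S$ and $Y_S^2-\EE Y_S^2$. Both $b|Y_S|$ and $b^2|Y_S^2-\EE Y_S^2|$ are at most $C\cosh(bY_S)e^{-b^2\EE Y_S^2/2}$. Apply the formula again with $w=\pm b$ and sum over $S$.
\end{proof}

For $k=2$ the factor $b^{-2}=a^2j$ is cancelled by the factor $1/j$ in (\ref{count}). Thus large domains obey the same bound as small ones.

\section{Proof of Theorem \ref{main}}

Fix a large integer $q$. The letter $\eps$ denotes a positive number, possibly different at each occurrence, which depends only on $n,q$ and tends to $0$ as $q\to\infty$. The constants $C,c>0$ may depend on $n,\alpha,q$. The degree $d$ is always large.

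\subsection{Smoothing the count}
Choose a $c$-separated set $X\subset M$ such that every point is within $1/2$ of $X$; thus $|X|=\Theta(d^n)$. We also require that, as $d\to\infty$, the set $X$ converges to the lattice $n^{-1}\mathbb Z^n$ around all but $o(d^n)$ of its points. To obtain this, take the Voronoi cells of a maximal $d^{1/4}$-separated set, put a copy of the lattice in each cell using normal coordinates, and adjust near the boundaries.

For $i\in X$ let $B_i$ be the closed ball of radius $1$ about $i$. Normalizing a fixed radial bump gives smooth scalar cutoffs $\chi_i$ with support $B_i$ and $\sum\chi_i^2=1$. Let $\cH$ be the $L^2$ Sobolev space of order $q+2n$ on the unit ball, with a rotation invariant norm. Identifying $B_i$ with this ball by normal coordinates, put
$$\iota G=(\chi_iG)_{i\in X}\in\cH^X,\qquad \hat v=\sum_i\chi_iv_i,\qquad\text{so that }\widehat{\iota G}=G.$$
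Let $\zeta=(\zeta_i)_{i\in X}$ be independent Gaussian fields with Cameron-Martin space $\cH$. They are of class $C^q$.

The function $G+\eta\hat\zeta$, $0<\eta\leq1$, is an instance of the toy model with $A_i=B_i$. Define
$$N^\eta(G)=\EE_\zeta N(G+\eta\hat\zeta),\qquad\Phi^\eta(G)=\EE_\zeta\sum_{|S|<\eta^{-9}}n_S.$$
By the Cameron-Martin formula and the moment bounds of Section 5.1, these are smooth in the directions $\hat v$, $v\in\cH^X$. For such a functional $\Psi$, let $D^k\Psi(G)$ be the $k$-th derivative of $v\mapsto\Psi(G+\hat v)$ at $0$. Its blocks $D_{i_1\dots i_k}\Psi$ are measured in Hilbert-Schmidt norm.

Let $f'$ be an independent copy of $f$. For $0<s\leq1$ put
$$t=\sqrt{1-s^2},\qquad g=tf+sf',\qquad\rho_s\Psi=\EE[D\Psi(g)\mid f]\in\cH^X.$$
Write $\Psi_k$ for the projection of $\Psi(f)$ on the $k$-th Wiener chaos. Our functionals are even, so $\Psi_k=0$ for odd $k$. Put $k_0=2$ if $\alpha<1$ and $k_0=4$ if $\alpha=1$. Then
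$$N(f)-\EE N(f)=\sum_{k\geq k_0}N_k.$$
Indeed, for $\alpha=1$ the space $H$ is irreducible, so the rotation invariant $N_2$ is a multiple of $\|f\|^2-\dim H$. It vanishes because $N(f)$ is independent of $\|f\|$. (This is the usual source of Berry's cancellation.)

We now state four lemmas, whose proofs are given in Section 5.

\begin{lemma}[Convergence of the gradients]\label{gradient}
For fixed $d$, $\Phi^\eta(f)\to N(f)$ in $L^2$ as $\eta\to0$. For $\eta\leq s^3$,
$$\EE\|\rho_s\Phi^\eta\|^2\leq C\eta^{-\eps}s^{-1}d^n,\qquad\EE\|\rho_s(\Phi^\eta-\Phi^{\eta/2})\|^2\leq C\eta^{1/80}s^{-1}d^n.$$
\end{lemma}

\begin{lemma}[Higher derivatives]\label{higher}
For $k\geq1$ and $i\in X$, the sum $\tau_i=\sum_{i_2,\dots,i_k}\|D_{ii_2\dots i_k}\Phi^\eta(f)\|$ satisfies $\EE\tau_i^2\leq C_k\eta^{-20k}$.
\end{lemma}

\begin{lemma}[The smoothed count]\label{clt}
In the cases of Theorem \ref{main}, fix $\eta$ and $j$. Then the variance of $d^{-n/2}\sum_{k_0\leq k<j}\Phi^\eta_k$ converges, and this variable tends in law to a centered Gaussian with the limiting variance.
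\end{lemma}

\begin{lemma}[Lower bound]\label{lower}
In the cases of Theorem \ref{main}, $\Var N(f)\geq cd^n$. In the other cases, $\Var N(f)\geq d^{\,n-1-\gamma}$ for every $\gamma>0$ and all large $d$.
\end{lemma}

It is important that the exponents $1/80$ and $20k$ do not depend on $n$.

\subsection{From the gradient to the variance}
Let $K(x,y)=K_x(y)=\EE f(x)f(y)$. Put $\kappa(x,y)=(1+\dist(x,y))^{-(n+1)/2}$ if $\alpha<1$, and $\kappa(x,y)=(1+\dist(x,y))^{-(n-1)/2}$ if $\alpha=1$. The following facts are checked in the Appendix.
\begin{itemize}
\item[(K1)] The kernel $K$ and each of its derivatives are $O(\kappa)$.
\item[(K2)] In normal coordinates $f$ converges in law, locally with all derivatives, to the stationary field whose spectral measure is uniform on $\{\alpha\leq|\xi|\leq1\}$.
\item[(K3)] For $h\in H$ and $\alpha<1$ we have $\sum_i\|\chi_ih\|_{\cH}^2\leq C\|h\|_H^2$. For $\alpha=1$ the sum is at most $Cd\|h\|^2_H$, and its part over a ball of radius $L\geq1$ is at most $CL^2\|h\|_H^2$.
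\item[(K4)] The vector $(f,\nabla f)(x)$ has bounded density. Its joint density with $(f,\nabla f)(y)$ is at most $C(1+\dist(x,y)^{-n-3})$.
\end{itemize}
Let $\cK=\iota\iota^*$ be the covariance operator of $\iota f$, where $\iota$ is restricted to $H$. Its blocks satisfy $\|\cK_{ij}\|\leq C\kappa(i,j)$. Let $\rho'$ be the projection of $\rho_s\Psi$ on the chaoses of order at least $k_0-1$. The gradient of $\Psi$ on $H$ is $\iota^*D\Psi$, so
$$\cE_s(\Psi):=\sum_{k\geq k_0}k\,t^{2k-2}\,\EE\Psi_k^2=\EE\langle\rho',\cK\rho'\rangle.$$
Note that $\cE_s^{1/2}$ is a continuous seminorm on $L^2$. Put $\Lambda=1$ in the cases of Theorem \ref{main}, and $\Lambda=d$ otherwise. We claim that for $\eta\leq s^3$,
\begin{equation}\label{energy}
\cE_s(N-\Phi^\eta)\leq C\Lambda\eta^{1/200}s^{-1}d^n,\qquad\cE_s(N)\leq C\Lambda s^{-3/2}d^n.
\end{equation}
If $\alpha<1$ or $\Lambda=d$, then $\|\cK\|\leq C\Lambda$ by (K3). The first bound follows by summing Lemma \ref{gradient} over $\eta,\eta/2,\dots$, and the second by then taking $\eta=s^3$.

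Now let $\alpha=1$ and $n\geq10^6$, and let $\Psi$ be $\Phi^\eta$ or $\Phi^\eta-\Phi^{\eta/2}$. Partition $X$ by the Voronoi cells of a maximal $L$-separated set. Write $\cK=\cK'+\cK''$, where $\cK'$ retains $\cK_{ij}$ when the cells of $i$ and $j$ are within distance $L$. Each cell has boundedly many such neighbors, so $\|\cK'\|\leq CL^2$ by (K3). Also $\|\cK''_{ij}\|\leq CL^{-(n-1)/2}$.

For $f_r=rf+\sqrt{1-r^2}f'$ put $\psi(r)=\EE\langle D\Psi(f),\cK''D\Psi(f_r)\rangle$. The chaos expansion shows that $\EE\langle\rho',\cK''\rho'\rangle$ is the value at $t^2$ of $\psi$ minus its quadratic Taylor polynomial at $0$. Gaussian integration by parts gives
$$\psi'''(r)=\EE\big\langle D^4\Psi(f),(\cK''\otimes\cK^{\otimes3})D^4\Psi(f_r)\big\rangle.$$
Expand into blocks and use $\kappa_2\kappa_3\kappa_4\leq\kappa_2^3+\kappa_3^3+\kappa_4^3$. By the symmetry of $D^4\Psi$ and Lemma \ref{higher},
\begin{equation}\label{far}
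|\psi'''|\leq C\eta^{-80}L^{-(n-1)/2}\sum_{i,j}\kappa(i,j)^3\leq C\eta^{-80}L^{-(n-1)/2}d^n.
\end{equation}
With $L=\eta^{-1/400}$ we get $\cE_s(\Psi)\leq C\eta^{-1/200}\EE\|\rho_s\Psi\|^2+C\eta d^n$. Now (\ref{energy}) follows from Lemma \ref{gradient} as before.

\subsection{Conclusion}
For $j\geq2$ and $s=j^{-1/2}$ we have
\begin{equation}\label{dyadic}
\sum_{j\leq k<2j}\EE N_k^2\leq Cj^{-1}\cE_s(N)\leq C\Lambda j^{-1/4}d^n.
\end{equation}
Together with the first bound of (\ref{energy}) for $s=1/2$, this gives, when $\Lambda=1$,
$$d^{-n}\,\EE\Big(N-\EE N-\sum_{k_0\leq k<j}\Phi_k^\eta\Big)^2\leq Cj^{-1/4}+C_j\eta^{1/200}.$$
So $d^{-n/2}(N-\EE N)$ is approximated in $L^2$, uniformly in $d$, by the variables of Lemma \ref{clt}. Hence its variance converges, and it tends in law to a Gaussian with the limiting variance. That variance is positive by Lemma \ref{lower}. \qed

\section{Proof of Theorem \ref{harm}}

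The lower bound is Lemma \ref{lower}. For the upper bound, repeat the proof of (\ref{far}) with $\cK$ in place of $\cK''$. This gives
$$\cE_s(\Phi^\eta)\leq C\eta^{-80}\sum_{i,j}\kappa(i,j)^4\leq C\eta^{-80}d^n\log d.$$
Take $\eta=d^{-1/81}$. By (\ref{energy}), $\cE_s(N)\leq C\eta^{1/200}s^{-1}d^{n+1}$ for $s\geq\eta^{1/3}$. Use this in (\ref{dyadic}) for $j\leq\eta^{-2/3}$, and use the last bound of (\ref{dyadic}) for larger $j$. Summing over dyadic $j$ gives $\Var N\leq Cd^{n+1-1/16200}$.

\subsection{The two-dimensional sphere}
Let $n=2$. Take a Lipschitz partition of unity $\psi_R$, $R=1,2,4,\dots$, on $[0,\infty)$, with $\psi_1$ supported in $[0,1]$ and the other $\psi_R$ in $[R/4,R]$. Let $N^{(R)}$ count the domains $\cC$ with the extra weight $\psi_R(\diam\cC)$. Each domain counted meets at least $cR$ of the balls $B_i$. The number of domains meeting $B_i$ is bounded in $L^2$ by Claim \ref{one} below. Thus $\|N^{(R)}\|_2\leq Cd^2/R$, and the terms with $R\geq d^{3/4}$ have total norm $O(d^{5/4})$.

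For $R<d^{3/4}$ write $N^{(R)}=\int_Ma_x\,dx$ with $a_x=\sum_{\cC}\psi_R(\diam\cC)p_{\cC}(x)$, where $p_{\cC}$ is the probability density proportional to $(R-\dist(\cdot,\cC))_+$. The same counting gives $\|a_x\|_2\leq C/R$.

Let $e_m$, $|m|\leq d$, be the standard orthonormal basis of the complexification of $H$ with pole $x$. Let $E_x$ be the span of those with $|m|\leq J=C_1(R+\log d)$, and let $\tilde a_x$ be $a_x$ evaluated on the projection of $f$ to $E_x$. We claim that $\|a_x-\tilde a_x\|_2\leq Cd^{-10}$ for a large constant $C_1$.

At distance $r$ from $x$ one has $|e_m|\leq r^{|m|}/|m|!$, by \cite[(7.33.1)]{Sz}. By this, elliptic estimates and Claim \ref{one}, the following hold outside an event of probability $Cd^{-50}$: the projection is within $d^{-900}$ of $f$ in $C^1(B(x,9R))$, and $|f|+|\nabla f|\geq d^{-100}$ everywhere. The flow in the proof of Claim \ref{stable} then matches the relevant domains and moves points by less than $d^{-700}$. Courant's theorem bounds the number of domains of either function by $Cd^2$, and the claim follows.

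Let $r=\dist(x,y)$ and let $T:E_y\to E_x$ be the orthogonal projection. Up to phases, its matrix entries are Wigner's functions $w_{mm'}(\theta)$ of degree $d$ at $\theta=r/d$. The function $u=w_{mm'}\sqrt{\sin\theta}$ satisfies $\int_0^\pi u^2=2/(2d+1)$ and (see \cite[Chapter 4]{VMK})
$$u''+Qu=0,\qquad Q=\Big(d+\frac12\Big)^2-\frac{m^2+m'^2-2mm'\cos\theta-1/4}{\sin^2\theta}.$$
On the interval $\sin\theta\geq10J/d$ we have $Q=\Theta(d^2)$ and $\int|Q'|/Q\leq C$. Hence $u^2+u'^2/Q$ is constant there up to a bounded factor. As $u$ oscillates with wavelength $\Theta(1/d)$, the normalization gives $u^2\leq C/d$. Thus $w_{mm'}^2\leq C/r$ for $r\geq20J$, and
\begin{equation}\label{wigner}
\|Te_m\|^2,\ \|T^*e_m\|^2\leq CJ/r,\qquad\|T\|^2\leq\min(1,CJ^2/r).
\end{equation}
These bounds are trivial for $r<20J$.

Let $A_x\in E_x^{\otimes k}$ be the symmetric kernel of the $k$-th chaos of $\tilde a_x$, where $k\geq4$. By polar decomposition,
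$$|\langle A_x,T^{\otimes k}A_y\rangle|^2\leq\langle A_x,|T^*|^{\otimes k}A_x\rangle\langle A_y,|T|^{\otimes k}A_y\rangle.$$
Apply the arithmetic-geometric mean inequality in an eigenbasis of $|T|$. It bounds the last factor by $\operatorname{tr}(|T|^k\varrho)$, where $\varrho\geq0$ is the contraction of $A_y$ with itself in $k-1$ variables. The operator $\varrho$ has trace $\|A_y\|^2$. It commutes with the rotations about $y$, so it is diagonal in the basis $e_m$. Therefore
$$\operatorname{tr}(|T|^k\varrho)\leq\|T\|^2\max_m\|Te_m\|^2\,\|A_y\|^2.$$
The other factor is treated in the same way. Summing over $k$ and integrating (\ref{wigner}) gives
$$\sum_{k\geq4}\EE\big(N_k^{(R)}\big)^2\leq\frac{Cd^2}{R^2}\int_0^{2d}\frac Jr\min\Big(1,\frac{J^2}r\Big)r\,dr\leq\frac{Cd^2J}{R^2}\min(d,J^2\log d).$$
The square roots of these bounds sum, over dyadic $R$, to $O(d^{5/4}(\log d)^{1/4})$. Since $N_1=N_2=N_3=0$, the theorem follows. \qed

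\section{Proofs of Lemmas}

\subsection{Three local estimates}
Write $|G|_1=|G|+|\nabla G|$. For $i\in X$ let $\|G\|_i$ be the $C^q$ norm of $G$ on $B(i,5)$, let $\mu_i(G)$ be the infimum of $|G|_1$ on $B(i,4)$, and let $W_i(G)$ be the number of domains meeting $B(i,3)$. A random function is \emph{tame} if every moment of $\|G\|_i$ is bounded uniformly in $i$ and $d$. Both $f$ and $\hat\zeta$ are tame. The first claim is a form of the stability argument of \cite{NS1}.

\begin{claim}[Stability]\label{stable}
Suppose that $\{|G|\leq|h|,\ |\nabla G|\leq5|h|_1\}\subset\bigcup_{i\in Y}B_i$. Then
$$|N(G+h)-N(G)|\leq\sum_{i\in Y}\big(W_i(G)+W_i(G+h)\big).$$
\end{claim}

\begin{proof}
Let $G_\theta=G+\theta h$, $0\leq\theta\leq1$. At a zero of $G_\theta$ outside these balls, $|\nabla G_\theta|>4|h|$. Cut off the vector field $-h\nabla G_\theta/|\nabla G_\theta|^2$ so that it has speed at most $1/2$ and is unchanged near the zeros outside $\bigcup_YB(i,2)$. Its flow carries each domain of $G$ that misses $\bigcup_YB(i,3)$ to a domain of $G+h$ of the same weight. The same holds in reverse time.
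\end{proof}

\begin{claim}[One ball]\label{one}
For fixed functions $G,F$, and for $\delta>0$ and $0<s\leq1$,
\begin{align}
W_i(G)&\leq C\big((1+\|G\|_i)/\mu_i(G)\big)^{n/q},\label{W}\\
\PP\{\mu_i(F+sf)\leq\delta\}&\leq C(1+\|F\|_i)\,\delta^{1-n/q}/s.\label{small}
\end{align}
Consequently, if $F$ is tame and independent of $f$, then $W_i(F+sf)$ has norm at most $Cs^{-\eps}$ in $L^p$, where $p=q/(8n)$.
\end{claim}

\begin{proof}
Put $\mu=\mu_i(G)$. Following the gradient of $|G|$ for at most unit length shows that each domain meeting $B(i,3)$ contains a point of $B(i,4)$ where $|G|\geq\mu/2$. Cover $B(i,4)$ by cubes of side $c(\mu/(1+\|G\|_i))^{1/q}$. On each cube $G$ is within $\mu/8$ of a Taylor polynomial $P$ of degree less than $q$. The part of the cube where $|P|>\mu/4$ has boundedly many components, and $G$ does not vanish on it. This proves (\ref{W}).

For (\ref{small}) we use Yomdin's quantitative Sard theorem \cite{Y}: if $\|u\|_{C^q}\leq1$ on a fixed ball in $\RR^n$ and $\delta\leq1$, then $u(\{|\nabla u|\leq\delta\})$ is covered by $C\delta^{-n/q}$ intervals of length $\delta$. Cover $B(i,4)$ by boundedly many balls $B(x,c)$ on which $K_x\geq1/2$. On such a ball $F+sf=K_x\cdot(u+sf(x))$, with $u$ independent of $f(x)$. If $|F+sf|_1\leq\delta$ at some point, then $|\nabla u|$ and $|u+sf(x)|$ are at most $C\delta$ there. Given $u$, this confines $sf(x)$ to a set of measure at most $C(1+\|u\|_{C^q})\delta^{1-n/q}$, which proves (\ref{small}).

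Finally, (\ref{small}) gives $\EE\mu_i^{-1/4}\leq C/s$, so $\EE W_i^p\leq Cs^{-1/2}$ by (\ref{W}) and Cauchy-Schwarz.
\end{proof}

Now let $F=af+\eta\hat\zeta$ with $1/2\leq a\leq1$ and $0\leq\eta\leq1$. For small $\sigma$ put
\begin{equation}\label{U}
A=\sigma^{-1/q},\qquad U=\{|F|_1\leq A^2\sigma\}.
\end{equation}
For tame $G$, the event $\|G\|_i>A$ has probability smaller than any power of $\sigma$; we call such events negligible. A point $z\in U$ is \emph{isolated} if $U\cap B(z,\sigma^{-3/(4n)})\subset B(z,\sigma^{1/4})$.

\begin{claim}[Two balls]\label{two}
The ball $B_i$ meets $U$ with probability at most $C\sigma^{1-\eps}$. It contains a non-isolated point of $U$ with probability at most $C\sigma^{5/4-\eps}$. If $\dist(i,j)\geq3$, then $B_i$ and $B_j$ both meet $U$ with probability at most $C\sigma^{2-\eps}$.
\end{claim}

\begin{proof}
The first bound is (\ref{small}). Let $\sigma^{1/4}\leq r\leq1$, and suppose that $U\cap B_i$ and $U\cap B_j$ contain points at distance at least $r$. Outside a negligible event, $|F|_1\leq2A^2\sigma$ on the $\sigma$-balls about both points. So the pairs in $B(i,2)\times B(j,2)$ at distance at least $r/2$, with this inequality at both points, have volume at least $c\sigma^{2n}$. By (K4) their expected volume is at most $C(A^2\sigma)^{2n+2}r^{-3}$. Our event therefore has probability at most $C\sigma^{2-\eps}r^{-3}$.

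Taking $r=1$ gives the third bound. For the second, take $r=\sigma^{1/4}$ when $\dist(i,j)<3$, and $r=1$ for the $O(\sigma^{-3/4})$ other relevant $j$.
\end{proof}

\subsection{Regularity of the mean}

\begin{lemma}\label{regular}
Let $h$ be tame, with $(f,h)$ independent of $(f',\zeta)$. For $0\leq\eta\leq1$ put $\phi(u)=\EE N(g+\eta\hat\zeta+uh)$. If $0<\ell\leq s^{3/2}$, then
$$|\phi(2\ell)-2\phi(\ell)+\phi(0)|\leq C\ell^{19/18}d^n.$$
\end{lemma}

\begin{proof}
By Claim \ref{one} we may assume that $\ell$ is small. Put $\sigma=\ell^{16/17}\leq s$. Splitting $f'$ into two independent copies, write $g+\eta\hat\zeta=F+\sigma f^*$, where $f^*$ is a copy of $f$ independent of $(F,h)$. The function $F$ has the law of $\sqrt{1-\sigma^2}f+\eta\hat\zeta$. Define $A$ and $U$ by (\ref{U}).

Let $Z$ be a maximal $1$-separated set of isolated points $z$ with $|h(z)|\leq A$, chosen measurably from $(F,h)$. It is automatically $\sigma^{-3/(4n)}$-separated. Let $\beta_z$ be a fixed bump, equal to $1$ on $B(z,1/2)$ and supported in $B(z,1)$. Let $[x]$ be a point of $\sigma^2\mathbb Z\cap[-2A\sigma,2A\sigma]$ nearest to $x$. For $u\in\{0,\ell,2\ell\}$ we compare
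$$G=F+\sigma f^*+uh\qquad\text{with}\qquad\tilde G=F+\sum_{z\in Z}[\sigma f^*(z)+uh(z)]\beta_z.$$

\emph{Step 1: moments.} Let $\overline W_i$ be the maximum of $W_i(\tilde G)$ over all possible values of the rounded coefficients. Off $U$ we have $|\tilde G|_1\geq\sigma$. Near a point of $U$, the difference $\tilde G-F$ is one of at most $\sigma^{-2}$ fixed constants. Apply (\ref{small}) to $F$ plus each of these constants, take a union bound, and use (\ref{W}). As in Claim \ref{one}, this gives $\|\overline W_i\|_p\leq C\sigma^{-\eps}$. The same bound holds for $W_i(G)$.

\emph{Step 2: comparison.} Call $i$ bad if one of the following holds:
\begin{itemize}
\item[(i)] $\|F\|_i+\|f^*\|_i+\|h\|_i>A$;
\item[(ii)] $B_i$ contains a non-isolated point of $U$;
\item[(iii)] $|G(y)|\leq A^2\sigma^{5/4}$ for some $y\in U\cap B_i$.
\end{itemize}
If (iii) holds and (i) fails, then $|F|_1\leq2A^2\sigma$ and $|G|\leq2A^2\sigma^{5/4}$ on a ball of radius $\sigma$. At a fixed point these inequalities have probability at most $C\sigma^{n+5/4-\eps}$, by (K4) and the independence of $f^*$. By Markov's inequality and Claim \ref{two}, $i$ is bad with probability at most $C\sigma^{5/4-\eps}$.

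Let $y\in B_i$ with $i$ not bad. If $y\notin U$, then $|G|_1\geq A^2\sigma/2$ and $|\tilde G-G|_1\leq CA\sigma$ at $y$. If $y\in U$, then $y$ is within $1$, and hence within $\sigma^{1/4}$, of a point of $Z$. In that case $|\tilde G(y)-G(y)|\leq CA\sigma^{5/4}<|G(y)|$. So Claim \ref{stable} applies with $Y$ the set of bad indices, and H\"older's inequality gives
\begin{equation}\label{compare}
\EE|N(G)-N(\tilde G)|\leq C\sigma^{5/4-\eps}d^n.
\end{equation}

\emph{Step 3: the toy model.} Condition on $(F,h)$. Then $\tilde G$ is an instance of Section 2, with $\xi_z=f^*(z)$ and $\theta_z=h(z)/\sigma$. For all values of $\xi$,
$$\sum_S|S|\,n_S\leq B:=\sum_{i:\,B_i\cap U\neq\emptyset}\overline W_i,\qquad\text{and}\qquad\EE B\leq C\sigma^{1-\eps}d^n.$$
For distinct $z,z'\in Z$, (K1) gives $|K(z,z')|\leq C\sigma^{3/16}$. So if $|S|\leq2\sigma^{-1/8}$, the covariance matrix of $\xi_S$ has all eigenvalues at least $1/2$. Lemma \ref{toy} therefore applies with $a=2A/\sigma$ to each dyadic $j\leq\sigma^{-1/8}$, and gives $|\phi_j''|\leq Ca^2B$. The larger sets $S$ have total weight at most $\sigma^{1/8}B$, and $n_\emptyset$ does not depend on $u$. The second difference of $\EE N(\tilde G)$ is thus at most
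$$C\big(\ell^2a^2\log(1/\sigma)+\sigma^{1/8}\big)\EE B\leq C\sigma^{9/8-\eps}d^n.$$
Since $\sigma^{9/8}=\ell^{18/17}$ and $18/17>19/18$, this and (\ref{compare}) prove the lemma.
\end{proof}

We record a consequence. Let $\eta\leq s^3$ and $h=\hat v$, where the components of $v\in\cH^X$ have uniformly bounded moments and $(f,v)$ is independent of $(f',\zeta)$. Then $\phi'(0)=\EE\langle\rho_sN^\eta,v\rangle$. Summing the lemma over $\ell/2,\ell/4,\dots$ shows that $\phi'(0)$ is within $C\ell^{1/18}d^n$ of $(\phi(\ell)-\phi(0))/\ell$. By Claims \ref{stable} and \ref{one}, removing $\eta\hat\zeta$ changes $\phi(0)$ and $\phi(\ell)$ by at most $C\eta^{1-\eps}s^{-1}d^n$. Hence, for $\ell\leq s^{3/2}$,
\begin{equation}\label{difference}
\Big|\EE\langle\rho_sN^\eta,v\rangle-\frac{\EE[N(g+\ell\hat v)-N(g)]}\ell\Big|\leq C\Big(\ell^{1/18}+\frac{\eta^{1-\eps}}{s\ell}\Big)d^n.
\end{equation}

\subsection{Proof of Lemma \ref{gradient}}
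For fixed $d$ and small $\eta$ we have $\Phi^\eta=N^\eta$. Also $N(f+\eta\hat\zeta)\to N(f)$ almost surely, with bounded fourth moments. This proves the first assertion.

Put $G=g+\eta\hat\zeta$ and $\delta_i=N(G)-N(G-\eta\chi_i\zeta_i)$. The subtracted term is independent of $\zeta_i$. So the Cameron-Martin formula gives, for $w\in\cH$,
$$\langle(\rho_sN^\eta)_i,w\rangle=\eta^{-1}\EE[\delta_i\langle\zeta_i,w\rangle\mid f].$$
By Claim \ref{stable}, $|\delta_i|\leq W_i(G)+W_i(G-\eta\chi_i\zeta_i)$, which is bounded in $L^p$. Moreover $\delta_i$ vanishes outside the event
\begin{equation}\label{Omega}
\Omega_i=\Big\{\min_{B_i}|g|_1\leq C\eta\sum_{\dist(i,j)\leq2}\|\zeta_j\|_{C^1}\Big\}.
\end{equation}
Let $b=\PP(\Omega_i\mid f)$. By (\ref{small}), $\EE b\leq C\eta^{1-\eps}$ and $b\leq C(1+\|f\|_i)\eta^{1-\eps}/s$. So $\EE b^k\leq C\eta^{k-\eps}s^{1-k}$, and H\"older's inequality gives
\begin{equation}\label{moments}
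\EE\|(\rho_sN^\eta)_i\|^k\leq C\eta^{-k}(\EE b^k)^{1-\eps}\leq C\eta^{-\eps}s^{1-k},\qquad k=2,3.
\end{equation}
We will twice use the inequality
\begin{equation}\label{interpolate}
\EE\|\rho\|^2\leq\Big(\sum_i\EE\|\rho_i\|\Big)^{1/2}\Big(\sum_i\EE\|\rho_i\|^3\Big)^{1/2}.
\end{equation}
The first sum equals $\EE\langle\rho,v\rangle$, where $v_i$ is a unit vector in the direction of $\rho_i$. In both applications $v$ is a function of $f$.

First take $\rho=\rho_s(N^\eta-N^{\eta/2})$. Apply (\ref{difference}) to $\eta$ and to $\eta/2$, with the same $v$ and with $\ell=\eta^{1/2}$. This gives $\sum\EE\|\rho_i\|\leq C\eta^{1/36}d^n$. By (\ref{moments}) and (\ref{interpolate}),
\begin{equation}\label{cauchy}
\EE\|\rho_s(N^\eta-N^{\eta/2})\|^2\leq C\eta^{1/72-\eps}s^{-1}d^n.
\end{equation}

Next take $\rho=\rho_s(N^\eta-\Phi^\eta)$. Condition on $(f,f')$ and apply Lemma \ref{toy} with $\xi=\zeta$, $\theta=v/\eta$, $a=1/\eta$ and $k=1$. Here $\sum|S|n_S\leq\sum_iW_i$, which has mean at most $Cs^{-\eps}d^n$ for the shifted functions. Summing over $j=\eta^{-9},2\eta^{-9},4\eta^{-9},\dots$ gives $\sum\EE\|\rho_i\|\leq C\eta^{7/2-\eps}d^n$. Only the $n_S$ with $i\in S$ depend on $\zeta_i$, and their sum is at most $W_i(G)$. Hence $\EE\|\rho_i\|^3\leq C\eta^{-3}$, and
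\begin{equation}\label{truncate}
\EE\|\rho_s(N^\eta-\Phi^\eta)\|^2\leq C\eta^{1/4-\eps}d^n.
\end{equation}
The lemma follows from (\ref{moments}), (\ref{cauchy}) and (\ref{truncate}). \qed

\subsection{Proof of Lemma \ref{higher}}
Put $m=\eta^{-9}$. For $\mathbf i=(i,i_2,\dots,i_k)$ let $Y_{\mathbf i}$ be the sum of the $n_S$ with $|S|<m$ and $S\supset\{i,i_2,\dots,i_k\}$. By the Cameron-Martin formula, $\eta^kD_{\mathbf i}\Phi^\eta/k!$ is a block of the kernel of the $k$-th chaos of $Y_{\mathbf i}$ with respect to $\zeta$. By hypercontractivity, the projection on this chaos is bounded from $L^r$ to $L^2$ for every $r>1$. So $\|D_{\mathbf i}\Phi^\eta\|\leq C_k\eta^{-k}\|Y_{\mathbf i}\|_{L^r(\zeta)}$, where we choose $1-1/r=1/(nk)$.

For fixed $i$ we have $\sum_{\mathbf i}Y_{\mathbf i}\leq m^{k-1}W_i(f+\eta\hat\zeta)$. Only tuples within distance $Cm$ of $i$ contribute, and there are at most $(Cm)^{nk}$ of them. H\"older's inequality now gives
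$$\tau_i\leq C_k\eta^{-k}m\Big(\EE_\zeta\sum_{\mathbf i}Y_{\mathbf i}^r\Big)^{1/r}\leq C_k\eta^{-k}m^k\|W_i(f+\eta\hat\zeta)\|_{L^2(\zeta)}.$$
Claim \ref{one} completes the proof. \qed

\subsection{Proof of Lemma \ref{clt}}
We follow the proof of the Breuer-Major theorem in \cite[Chapter 7]{NP}. Constants may now depend on $\eta$ and $k$. Write $\Phi^\eta=\sum_ia_i$, where $a_i=\EE_\zeta\sum n_S/|S|$ and the sum is over $S\ni i$ with $|S|<\eta^{-9}$. The tensor $\EE D^ka_i(f)$ has bounded norm and involves only indices at bounded distance from $i$. So the kernels $T_i\in H^{\otimes k}$ of the $k$-th chaos of the $a_i$ satisfy, with $\kappa_{ij}=\kappa(i,j)$,
\begin{align*}
|\langle T_i,T_j\rangle|&\leq C\kappa_{ij}^k,\\
|\langle T_i\otimes_rT_j,T_{i'}\otimes_rT_{j'}\rangle|&\leq C(\kappa_{ij}\kappa_{i'j'})^r(\kappa_{ii'}\kappa_{jj'})^{k-r},
\end{align*}
where $\otimes_r$ is contraction in $r$ variables. For $k\geq k_0$, the sum of $\kappa_{ij}^k$ over $\dist(i,j)\geq L$ is at most $C/(1+L)$.

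Sum the second bound over all four indices, for $0<r<k$. The terms in which the four distances are less than $L$ contribute $O_L(d^n)$. By H\"older's inequality with exponents $k/r$ and $k/(k-r)$, the others contribute at most $CL^{-1/k}d^{2n}$. So all proper contractions of $d^{-n/2}\sum T_i$ tend to zero. For finitely many multiple integrals of different orders with convergent variances, this implies convergence to independent Gaussians \cite[Theorems 5.2.7 and 6.2.3]{NP}.

It remains to prove that $d^{-n}\sum_{i,j}\langle T_i,T_j\rangle$ converges. By the first bound and the choice of $X$, it suffices to treat $\langle T_i,T_j\rangle$ when $X$ converges to the lattice around $i$, and $j$ has a fixed offset from $i$. By (K2), $f+\eta\hat\zeta$ converges locally in law. By Bulinskaya's lemma, the zero set of the limit is almost surely regular and transverse to the unit spheres about the lattice points. At such a function the $n_S$ are locally constant, also under small deformations of the balls. With the moment bounds on $W_i$, it follows that
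$$\EE[a_i(f)a_j(f_r)]=\sum_kr^k\,\EE[(a_i)_k(a_j)_k]$$
converges for each $r\in[0,1]$. These power series are uniformly bounded on the unit disk, so their coefficients converge. \qed

\subsection{Proof of Lemma \ref{lower}}
The barrier of \cite{NS1,LL} forces a component to exist. We need one which is about to lose a component.

\begin{claim}[A pinched barrier]
There are a function $u$ on $\RR^n$, the Fourier transform of a smooth density on the unit sphere, and a round sphere $\Gamma$ through $0$, such that $u(0)=0$, $\nabla u(0)=0$ and $u(y)\leq-c|y|^2$ on $\Gamma$.
\end{claim}

\begin{proof}
Let $j_l(r)=r^{1-n/2}J_{l+n/2-1}(r)$. Let $Y_l$ be the zonal harmonic on $S^{n-1}$ with pole $\omega_0$ and $Y_l(\omega_0)=1$. Take $R$ slightly larger than the first zero of $j_0$, and put $\lambda_l=j_l'(R)/j_l(R)$. Then $\lambda_1<\lambda_0$, while $\lambda_l\to+\infty$ as $l\to\infty$. Choose $l$ and $a\in(0,1)$ with $a\lambda_1+(1-a)\lambda_l=\lambda_0$, and set
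$$u(r\omega)=a\frac{j_1(r)}{j_1(R)}Y_1(\omega)+(1-a)\frac{j_l(r)}{j_l(R)}Y_l(\omega)-\frac{j_0(r)}{j_0(R)}.$$
For $r=R$ we have $u\leq a(\omega\cdot\omega_0-1)$. Both $u$ and $\nabla u$ vanish at $R\omega_0$. Translate this point to the origin.
\end{proof}

The Hessian of $u$ at $0$ is negative definite along $\Gamma$, and it has trace zero because $\Delta u=-u$. So it is nondegenerate, and positive in the normal direction. Let $G$ be $C^2$-close to $u$ on a fixed large ball. It has a unique critical point $z$ near $0$, and $G<G(z)$ on $z+\Gamma$ except at $z$.

If the critical value crosses zero upwards, the Morse lemma shows that two local positive regions merge. They belonged to different domains, since $z+\Gamma$ encloses one of them. The negative domains are unaffected: for $n\geq3$ the local negative region stays connected, and for $n=2$ its two halves are joined along $z+\Gamma$. Thus \emph{$N$ drops by exactly one}.

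\emph{The test variable.} In the cases of Theorem \ref{main}, let $s$ be a small constant. Otherwise let $s=d^{-1-\gamma/2}$, where we may assume $\gamma\leq1$, and take $q$ large in terms of $\gamma$. Put $\eta=s^{1000}$. Write $tf=F+sf_1$, where $F=\sqrt{1-2s^2}f_0$ and $f_0,f_1$ are independent copies of $f$. Thus $g=F+sf_1+sf'$. Define $A$ and $U$ by (\ref{U}) with $\sigma=s$.

Fix $\Theta(d^n)$ disjoint balls of a large constant radius. Consider those in which $F$ is sufficiently $C^2$-close to $u$ in normal coordinates, and in which the critical point $z$ near the center is isolated and has $F(z)\in[s/2,s]$. Let $Z$ be the set of these points. We claim that
\begin{equation}\label{sites}
cs\,d^n\leq\EE|Z|\leq Cs^{1-\eps}d^n.
\end{equation}
The upper bound follows from Claim \ref{two}. For the lower bound, let $x$ be a center and write $f_0=f_0(x)K_x+f^\perp$. The spectrum of $u$ lies in the support of the spectral measure in (K2), so $u$ is in the support of the limit field. As $u(0)=0$, the function $f^\perp$ lies in any prescribed neighborhood of $u$ with probability at least some $c>0$. Given such an $f^\perp$, the critical value is a function of the independent variable $f_0(x)$, with derivative close to $1$ and a zero close to $0$. It lies in $[s/2,s]$ with probability at least $cs$. By Claim \ref{two}, requiring isolation costs only $Cs^{5/4-\eps}$. This proves (\ref{sites}).

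Let $\He_k$ be the Hermite polynomials, and put
$$T=\sum_{z\in Z}\He_6(f_1(z)),\qquad\xi_z=\He_5(f_1(z)),\qquad V=\sum_{z\in Z}\xi_zK_z.$$
The sums of $\kappa^5$ over separated sets are bounded for all $n\geq2$, so $\EE T^2\leq C\EE|Z|$. Integration by parts in $f_1$ gives
\begin{equation}\label{parts}
\EE[T\Phi^\eta(g)]=s\,\EE\langle\rho_s\Phi^\eta,\iota V\rangle.
\end{equation}
Let $\beta_z$ and $\omega_z$ be cutoffs equal to $1$ on $B(z,10)$ and $B(z,L)$, and supported in $B(z,11)$ and $B(z,L+1)$. Here $L=s^{-1/2}$ if $\alpha=1$ and $n\geq10^6$; in all other cases $L=\infty$ and $\omega_z=1$. Split $V=h+e+e'$ by inserting the factors $\beta_z$, $\omega_z-\beta_z$ and $1-\omega_z$ into the sum.

\emph{The main term.} Add the summands of $\ell h$ to $g$ one at a time, with $\ell=s^{3/2}$. By Claims \ref{stable} and \ref{one} we may discard the negligible event that $f_1$ or $f'$ has norm greater than $A$ near $z$. Since $z$ is isolated, the only singular zero that can occur while $\theta\ell\xi_zK_z\beta_z$ is added, $0\leq\theta\leq1$, is the critical point near $z$. The critical value is
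$$F(z)+sf_1(z)+sf'(z)+\theta\ell\xi_z+O(A^2s^2).$$
Let $\varphi$ be the standard Gaussian density and $w=F(z)/s\in[1/2,1]$. Integrating over $f'(z)$, we find that the mean change of $N$ at this step, given $F$, is
$$-s^{1/2}\!\int\!\He_5(x)\varphi(w+x)\varphi(x)\,dx+O(s^{1-\eps})=cs^{1/2}\He_5\Big(\frac w{\sqrt2}\Big)e^{-w^2/4}+O(s^{1-\eps}).$$
The polynomial $\He_5(x)=x^5-10x^3+15x$ is positive on $(0,1]$. So (\ref{sites}) and (\ref{difference}) give $\EE\langle\rho_sN^\eta,\iota h\rangle\geq c_0d^n$ for small $s$, with $c_0>0$ independent of $s$.

\emph{The term $e$.} Put $\Lambda'=\max_i\sum_{j:\,\dist(i,j)\leq L+3}\kappa(i,j)^2$. This is $O(1)$ for $\alpha<1$ and $O(\min(L,d))$ for $\alpha=1$. Thus $s\Lambda'$ is at most $Cs^{1/2}$ in the cases of Theorem \ref{main}, and at most $Cs^{\gamma/3}$ otherwise. Since $\EE[\xi_z\xi_{z'}\mid F]=5!\,K(z,z')^5$, Schur's test gives
$$\EE\big[\|\chi_ie\|_{\cH}^2\mid F\big]\leq C\sum_{z\in Z,\ 9\leq\dist(i,z)\leq L+2}\kappa(i,z)^2\leq C\Lambda'.$$
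By the last bound of Claim \ref{two}, the mean of $\|\chi_ie\|_{\cH}^2\mathbf 1\{B_i\cap U\neq\emptyset\}$ is at most $Cs^{2-\eps}\Lambda'$. The event $\Omega_i\cap\{B_i\cap U=\emptyset\}$, with $\Omega_i$ as in (\ref{Omega}), is negligible. So the balls missing $U$ contribute $O(sd^n)$ to $\EE\langle\rho_sN^\eta,\iota e\rangle$. By Cauchy-Schwarz and (\ref{moments}),
$$|\EE\langle\rho_sN^\eta,\iota e\rangle|\leq Cs^{-\eps}(s\Lambda')^{1/2}d^n.$$
By (\ref{truncate}), replacing $N^\eta$ by $\Phi^\eta$ in the terms $h$ and $e$ costs $O(sd^n)$.

\emph{The term $e'$.} This is present only when $\alpha=1$ and $n\geq10^6$. Five more integrations by parts give
$$\EE\langle\rho_s\Phi^\eta,\iota e'\rangle=s^5\,\EE\sum_{z\in Z}\big\langle D^6\Phi^\eta(g),\iota((1-\omega_z)K_z)\otimes(\iota K_z)^{\otimes5}\big\rangle.$$
As in (\ref{far}), Lemma \ref{higher} bounds this by $C\eta^{-60}L^{-(n-1)/2}d^n\leq Csd^n$.

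For small $s$ the main term dominates, so (\ref{parts}) is at least $c_0sd^n/2$. The variable $T$ is independent of $f'$ and orthogonal to all polynomials in $g$ of degree at most $5$. Hence, by (\ref{energy}) and $\Lambda\leq1/s$,
$$|\EE[T\,(N-\Phi^\eta)(g)]|\leq\|T\|_2\,\cE_s(N-\Phi^\eta)^{1/2}\leq Cs^{3/2}d^n.$$
Therefore $\EE[TN(g)]\geq csd^n$, and
$$\Var N\geq\frac{(\EE[TN(g)])^2}{\EE T^2}\geq cs^{1+\eps}d^n.$$
This proves both assertions of the lemma. \qed

\section{Appendix}

\subsection{Decay and local limit}
Let $P_l^{(\lambda)}$ be the Gegenbauer polynomials, equal to zero for $l<0$, and let $\lambda=(n-1)/2$. The reproducing kernel of $H_{n,l}$ for the uniform probability measure is $\frac{l+\lambda}\lambda P_l^{(\lambda)}=P_l^{(\lambda+1)}-P_{l-2}^{(\lambda+1)}$. If $l_0$ is the lowest degree in the window, then as functions of the cosine of the angle,
$$K=\frac{P_d^{(\lambda+1)}-P_{l_0-2}^{(\lambda+1)}}{\dim H}\quad(\alpha<1),\qquad K=\frac{P_d^{(\lambda)}}{P_d^{(\lambda)}(1)}\quad(\alpha=1).$$
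For $0\leq\theta\leq\pi/2$ and $\nu>0$ one has $|P_l^{(\nu)}(\cos\theta)|\leq Cl^{2\nu-1}(1+l\theta)^{-\nu}$ \cite[(7.33.6)]{Sz}. This gives $|K|\leq C\kappa$. Since $(P_l^{(\nu)})'=2\nu P_{l-1}^{(\nu+1)}$, each derivative in $\cos\theta$ costs a factor $Cd^2/(1+d\theta)$. All derivatives of $\cos\theta$ on $M\times M$ of positive order are $O((1+d\theta)/d^2)$, and (K1) follows.

By the Mehler-Heine formula \cite[Theorem 8.1.1]{Sz}, if $l/d\to a$, then the normalized kernel of $H_{n,l}$ tends to the Fourier transform of the uniform measure on $\{|\xi|=a\}$. Summing with the weights $\dim H_{n,l}\sim cl^{n-1}$ and using (K1) gives (K2).

\subsection{Norms}
The Laplacian of $M$ is bounded on $H$, uniformly in $d$. Interior elliptic estimates therefore give
$$\sum_i\|\chi_ih\|_{\cH}^2\leq C\|h\|_{L^2(M)}^2\leq\frac{Cd^n}{\dim H}\|h\|_H^2.$$
For $\alpha=1$ they also give $\|\chi_ih\|_{\cH}\leq C\|h\|_{L^2(B(i,2))}$. Sogge's inequality \cite{So} states that $\|h\|_{L^r(S^n)}\leq Cd^{1/r}\|h\|_{L^2(S^n)}$ on $H_{n,d}$ for $r=2(n+1)/(n-1)$. After rescaling it reads $\|h\|_{L^r(M)}\leq C\|h\|_H$. By H\"older's inequality, the integral of $h^2$ over a ball of radius $L$ is at most $CL^{2n/(n+1)}\|h\|_H^2$. This proves (K3).

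\subsection{Nondegeneracy}
By (K1) and (K2), the one-point bound in (K4) holds, and so does the two-point bound at large distances. For the limit field, a linear relation between the two vectors at $x\neq y$ would give affine functions $P,P'$ with $P(\xi)+P'(\xi)e^{i\xi\cdot(x-y)}=0$ on the unit sphere. On a great circle not orthogonal to $x-y$, the exponential is not a ratio of trigonometric polynomials. Hence $P=P'=0$, which settles distances in a compact subset of $(0,\infty)$.

At a small distance $r$, pass to divided differences along the geodesic from $x$ to $y$. The Jacobian is $r^{-4}$ for the values and the longitudinal derivatives, and $r^{-(n-1)}$ for the transversal ones. As $r\to0$ the new vector tends, up to constant factors, to
$$(f,\ \partial_1f,\ \partial_1^2f,\ \partial_1^3f,\ \partial_jf,\ \partial_1\partial_jf)_{j\geq2}.$$
This is nondegenerate for the limit field, because $1,\xi_1,\xi_1^2,\xi_1^3,\xi_j,\xi_1\xi_j$ are linearly independent on $S^{n-1}$ for $n\geq2$. This proves (K4).

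\end{document}
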